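\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Maximal operators and Hilbert transforms along Lipschitz vector fields: estimates for every $p>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximal operator with $J$ scales along a planar Lipschitz vector field has $L^p$ norm $O(J^\epsilon)$ for every $p>1$ and every $\epsilon>0$. The same holds for the truncated Hilbert transform when $1<p\le2$. Thus the $L^p$ forms of the conjectures of Zygmund and Stein hold all the way down to $p>1$, up to a subpolynomial loss in the number of scales.
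\end{abstract}

\section{Statement of the main results}

Let $v:\R^2\to S^1$ have Lipschitz constant at most $1$, and put $\epsilon_0=1/100$. For $0<r\le\epsilon_0$ define
\[
A_{v,r}f(x)=\frac1{2r}\int_{-r}^{r}f(x+tv(x))\,dt,\qquad
H_{v,r}f(x)=\int_{r<|t|<\epsilon_0}f(x+tv(x))\,\frac{dt}t .
\]
The conjectures of Zygmund and Stein, in their $L^p$ form, ask for $L^p$ bounds on $\sup_rA_{v,r}|f|$ and for $L^p$ bounds on $H_{v,r}$ that are uniform in $r$.

For analytic $v$, Bourgain \cite{Bo} bounded the maximal operator on $L^2$, and Stein and Street \cite{SS} bounded both operators for all $p>1$. Bourgain's argument needs only a sublevel set condition on $v$. Guo \cite{Guo} gave a geometric proof under that condition, and Zhang \cite{Zh} weakened it. For general Lipschitz fields there are the results of Lacey and Li \cite{LL1,LL2}, a partial result of Katz \cite{Ka}, and the recent uniform $L^2$ bound for $H_{v,r}$ in \cite{OA}.

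Below $L^2$, bounds for the full operators have required more structure. The Hilbert transform is bounded for $p>3/2$ if the field depends on one variable \cite{BT} or is constant along suitable Lipschitz curves \cite{Guo2}, and for $p>1$ in a lacunary model \cite{GT}. For a general field, an operator with $J$ scales has norm $O(J)$ on $L^1$, so even a uniform $L^2$ bound interpolates only to $J^{2/p-1}$. We replace this power by
\[
\Gamma_p(J)=C_p\exp\big(C_p(\log\log J)^2\big),\qquad J\ge16,
\]
which is $O_{p,\epsilon}(J^\epsilon)$ for every $\epsilon>0$. Here $C_p$ depends only on $p$.

\begin{thm}\label{thmM}
Let $1<p<\infty$. For any radii $r_1,\dots,r_J\in(0,\epsilon_0]$,
\[
\Big\|\max_{1\le j\le J}A_{v,r_j}|f|\Big\|_p\le\Gamma_p(J)\|f\|_p .
\]
\end{thm}

\begin{thm}\label{thmH}
Let $1<p\le2$ and $2^{-J}\le r\le\epsilon_0$. Then $\|H_{v,r}f\|_p\le\Gamma_p(J)\|f\|_p$.
\end{thm}

\begin{cor}\label{cor}
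Let $1<p<\infty$ and $f\in L^p(\R^2)$. Suppose that, for some $\gamma>0$, $\|f(\cdot+y)-f\|_p=O\big((\log1/|y|)^{-\gamma}\big)$ as $y\to0$. Then $\sup_rA_{v,r}|f|\in L^p$, and $A_{v,r}f\to f$ almost everywhere as $r\to0$.
\end{cor}

\begin{rem}
The range $p>1$ is optimal: for a constant field and $J$ consecutive dyadic radii, the $L^1$ norm of the maximal operator is comparable to $J$. We do not remove the dependence on $J$, so the conjectured uniform bounds are not proved here. For the maximal operator, $J$ enters only through Lemma \ref{lemLP}. The main estimate, Proposition \ref{main}, is uniform in $J$.
\end{rem}

The proof first reduces to functions with a single vertical frequency scale. Averages of such a function that exhibit cancellation are absorbed by a bootstrap in the manner of Nagel, Stein and Wainger \cite{NSW}. For the other averages we use a geometric fact. Two crossing segments cannot both carry an oscillating function without cancellation, unless its mass concentrates at the scale where the segments separate. Along one segment this happens at few scales. Hence the slopes of such segments through a point form a shallow tree, and the Lipschitz condition limits the total weight of that tree.

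Measuring how often the field points along a segment is an idea of Lacey and Li \cite{LL2}, and the associated packing arguments go back to them and to Bateman \cite{Ba}. A hierarchy of directions, with a gain from separated frequencies, also appears in the $L^2$ argument of \cite{OA}. We use no result from these papers. Apart from standard Calder\'on--Zygmund and Littlewood--Paley theory, we quote a theorem of Di Plinio, Guo, Thiele and Zorin-Kranich \cite{DGTZ} and, for Theorem \ref{thmH}, an inequality of Karagulyan \cite{Kar}.

\medskip
{\bf Notations:} $X\lesssim Y$ means $X\le CY$. The constant may depend on $p$, except in Sections \ref{secgeo}--\ref{secall}, where it is absolute unless it carries a subscript. The \emph{scale} of a dyadic interval $I$ is $-\log_2|I|$, and $\D_d(I)$ is the set of its $2^d$ dyadic subintervals of length $2^{-d}|I|$.

\section{Reduction to slopes and dyadic intervals}\label{secred}

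By interpolation with $L^\infty$ we may assume $1<p\le2$. From now on points are written $z=(x,y)$. By symmetry it suffices to work on the set where $|v_2|\le|v_1|$. There $u=v_2/v_1$ is bounded and $2$-Lipschitz, and we extend it to the plane with these properties.

For $|t|\le1/4$ the map $(x,y)\mapsto(x+t,y+tu(x,y))$ changes measure by at most a factor $2$. So an average at a single scale is bounded on $L^p$, and we may discard $O_p(1)$ of the largest dyadic scales. After a dilation in $x$, all radii are at most $2^{-10}$ and
\begin{equation}\label{lip}
|u(x,y)-u(x,y')|\le\eta|y-y'|,
\end{equation}
where $\eta=\eta(p)\le1/100$ is fixed in Section \ref{secgeo}. Only \eqref{lip} and the boundedness and measurability of $u$ will be used. These hypotheses are invariant under dilations in $y$, with $u$ rescaled as a slope.

An interval of length $2r$ lies in an interval from one of three shifted dyadic grids whose length is the power of $2$ in $(6r,12r]$. Fix one grid and a set of at most $J$ dyadic lengths, none exceeding $1$. For $z=(x,y)$ and $I\ni x$ put
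\[
\ell_z(s)=y+(s-x)u(z),\qquad A_If(z)=\frac1{|I|}\int_If(s,\ell_z(s))\,ds,
\]
and let $Mf(z)=\max_I|A_If(z)|$, where $I\ni x$ has one of the given lengths. The $L^p$ norm $N$ of $M$ is finite. Theorem \ref{thmM} follows once we show that $N\le\Gamma_p(J)$.

\section{The frequency decomposition}

Let $P_k$ and $\tilde P_k$, $k\in\Z$, be multipliers in $y$ with smooth real symbols $m(2^{-k/100}\xi)$ and $\tilde m(2^{-k/100}\xi)$. We take $m$ supported in $\pm[1,1.01]$ with $\sum_kP_k=1$. We take $\tilde m$ equal to $1$ on $\pm[0.99,1.03]$ and supported in $\pm[0.98,1.04]$. Theorem 1.1 of \cite{DGTZ}, applied to each residue class of $k$ modulo $100$, says the following. If $b:\R\to\R$ has Lipschitz constant at most $1/100$ and $T_bg(y)=g(y+b(y))$, then
\begin{equation}\label{dgtz}
\Big\|\sum_k|(1-\tilde P_k)T_bP_kg|\Big\|_p\lesssim\|b\|_{\rm Lip}\|g\|_p,\qquad1<p<\infty .
\end{equation}

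The next lemma plays the role that the Chang--Wilson--Wolff inequality \cite{CWW} plays in \cite{De}. By density we assume that only finitely many $P_kf$ are nonzero.

\begin{lem}\label{lemLP}
$\|Mf\|_p\lesssim\|f\|_p+\log J\,\big\|\big(\sum_k(MP_kf)^2\big)^{1/2}\big\|_p$.
\end{lem}

\begin{proof}
Apply \eqref{dgtz} with $b=(s-x)u(x,\cdot)$ and use Minkowski's inequality. For intervals of a given length $r$, the terms $(1-\tilde P_k)A_IP_kf$ contribute $O(r\|f\|_p)$ in total. This is summable over dyadic $r\le1$.

It remains to bound $\max_I|\sum_k\tilde P_kA_IP_kf|$ for fixed $x$. Let $q=2\log J$. The operator $(F_k)\mapsto\sum_k\tilde P_kF_k$ maps $L^q(\ell^2)$ to $L^q$ with norm $O(q)$. Acting separately for each $I$, it maps $L^q(\ell^q(\ell^2))$ to $L^q(\ell^q)$ with the same norm. Its kernel satisfies the standard estimates uniformly in $q$, so by vector-valued Calder\'on--Zygmund theory it maps $L^p(\ell^q(\ell^2))$ to $L^p(\ell^q)$ with norm $O(q)$. On $J$ coordinates the $\ell^q$ and $\ell^\infty$ norms are comparable.
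\end{proof}

Fix $a$ with $1/p<a<1$. Let $\varphi\in L^p(\R^2)$ have $y$-frequencies in $1/2\le|\xi|\le2$. Its Peetre maximal function is
\[
W(s,y)=\sup_t|\varphi(s,y+t)|(1+|t|)^{-a}.
\]
It satisfies
\begin{equation}\label{peetre}
|\varphi|\le W,\quad|\partial_y\varphi|+|\partial_y^{-1}\varphi|\lesssim W,\quad W(s,y+t)\le(1+|t|)^aW(s,y).
\end{equation}
Also $W\lesssim(M_y|\varphi|^{1/a})^a$, where $M_y$ is the Hardy--Littlewood operator in $y$. Hence $\|W\|_p\lesssim\|\varphi\|_p$. For $0<c<1$, let $M_c\varphi(z)$ be the maximum of $|A_I\varphi(z)|$ over those admissible $I$ with $|A_I\varphi(z)|>cA_IW(z)$, and zero if there are none.

\begin{prop}\label{main}
If $c$ is small enough depending on $p$, then
\[
\|M_c\varphi\|_p\le K_c\|\varphi\|_p,\qquad K_c=\exp\big(C_p\log^2(1/c)\big).
\]
The constants do not depend on $J$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmM}, assuming Proposition \ref{main}]
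We have $M\varphi\le cMW+M_c\varphi$. After a dilation in $y$ this applies to each frequency band. So the map $(f_k)\mapsto(MP_kf_k)$ has norm $\lesssim cN+K_c$ on $L^p(\ell^p)$. Since $|P_kf_k|\lesssim M_y(\sup_k|f_k|)$, it has norm $\lesssim N$ on $L^p(\ell^\infty)$. Linearize, interpolate to $L^p(\ell^2)$, and take $f_k=\tilde P_kf$. Lemma \ref{lemLP} gives
\[
N\lesssim1+\log J\,(cN+K_c)^{p/2}N^{1-p/2}.
\]
Take $c$ to be a small multiple of $(\log J)^{-2}$. The term containing $cN$ is absorbed by the left side, and $N\lesssim K_c(\log J)^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $f_n$ be a smooth Fourier truncation of $f$ at frequency $2^{2^n}$. Put $g_0=f_0$ and $g_n=f_n-f_{n-1}$, so that $\|g_n\|_p\lesssim2^{-\gamma n}$. For $r<2^{-2^n}$, $A_{v,r}|g_n|$ is dominated by the Hardy--Littlewood maximal function of $g_n$. The other radii occupy $O(2^n)$ dyadic scales. Hence $\|\sup_rA_{v,r}|g_n|\|_p\lesssim\Gamma_p(2^{n+4})2^{-\gamma n}$, which is summable in $n$. Each $f_n$ is continuous, and both conclusions follow.
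\end{proof}

\section{Geometric properties of pairs of lines}\label{secgeo}

We begin the proof of Proposition \ref{main}. The parameters are chosen in the following order. First, $L$ is a large integer depending on $p$, and
\[
T=2^L,\qquad\kappa=T^{-20},\qquad\eta=1/(4T).
\]
Next, $c$ is small, $h=\log(1/c)$ and $n_0=\lceil4h/\kappa\rceil$. Finally, $R\ge T$ is a power of $2$ such that $\log_2R>n_0$, $R^{a-1}\le c^3$ and $\log R\le C_ph$.

Write $\|g\|^2=\int|g(y)|^2(1+|y|)^{-4}dy$ and $\tau_tg=g(\cdot+t)$. Then $\|\tau_tg\|\le(1+|t|)^2\|g\|$. If $g$ has frequencies in $1/2\le|\xi|\le2$, then $|g(0)|+\|g'\|\lesssim\|g\|$, and
\begin{equation}\label{arch}
|t|\,\|g\|\lesssim\|\tau_tg-\gamma g\|\qquad(|t|\le1,\ \gamma\in\R).
\end{equation}
Indeed, $|e^{it\xi}-\gamma|\ge|\sin t\xi|\gtrsim|t|$ for $1/4\le|\xi|\le3$. So a smooth cutoff of $(e^{it\xi}-\gamma)^{-1}$ to this set has a kernel of size $O(|t|^{-1}(1+|y|)^{-4})$.

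Given a line $y=\ell(s)$, put $\varphi_s=\varphi(s,\ell(s)+\cdot)$ and $W_s=W(s,\ell(s))$. For a dyadic interval $I$ on which $W_s$ is integrable, define
\[
w(I)=\int_IW_s\,ds,\quad\Psi(I)=\int_I\varphi_s\,ds,\quad B(I)=\frac{\Psi(I)}{w(I)},\quad\En(I)=w(I)\|B(I)\|^2,
\]
with $B(I)=0$ if $w(I)=0$. By \eqref{peetre}, $\|\varphi_s\|\le\sqrt2\,W_s$, so $\En(I)\le2w(I)$. We also have
\begin{equation}\label{pyth}
\sum_{I'\in\D_d(I)}\En(I')-\En(I)=\sum_{I'\in\D_d(I)}w(I')\|B(I')-B(I)\|^2 .
\end{equation}

\begin{defi}
With respect to $\ell$, the interval $I$ is
\begin{itemize}
\item \emph{unstable} if $\sum_{I'\in\D_d(I)}\En(I')>e^{\kappa d}\En(I)$ for some $d\ge1$;
\item \emph{weak} if $\|B(I)\|\le c^2$;
\item \emph{concentrated} if two members of $\D_L(I)$ together carry at least $(1-1/T)w(I)$ of the mass $w$;
\item \emph{rough} if some dyadic $I'\subset I$ of length $R^{-10}|I|$ satisfies
\[
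|w(I')-R^{-10}w(I)|+\|\Psi(I')-R^{-10}\Psi(I)\|>R^{-20}w(I).
\]
\end{itemize}
\end{defi}

In the next two lemmas, $\ell$ and $\tilde\ell$ are lines whose slopes differ by $\alpha>0$, and $|\ell-\tilde\ell|\le2$ at some point of $I$. A tilde marks quantities defined from $\tilde\ell$. With $t(s)=\tilde\ell(s)-\ell(s)$ we have $\tilde\Psi(I)=\int_I\tau_{t(s)}\varphi_s\,ds$.

\begin{lem}\label{near}
Suppose $1/2<\alpha|I|\le1$ and $w(I)>0$. If $I$ is unstable for neither line, then it is concentrated for both.
\end{lem}

\begin{proof}
Here $|t(s)|\le3$ on $I$, so $w$ and $\tilde w$ are comparable on subintervals. Write $B=B(I)$ and $\tilde B=\tilde B(I)$, and assume by symmetry that $\|\tilde B\|\le\|B\|$. We have $B\ne0$, since otherwise all subintervals would have $\En=0$, forcing $w(I)=0$. Put $\mu=w(I)\|B\|$. By \eqref{pyth} and the Cauchy--Schwarz inequality,
\begin{equation}\label{stable}
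\sum_{I'\in\D_d(I)}\|\Psi(I')-w(I')B\|\le(e^{\kappa d}-1)^{1/2}\mu\lesssim\kappa^{1/2}2^{d/4}\mu .
\end{equation}
The same final bound holds for $\tilde\ell$.

Let $\Phi(s)=\int_{\inf I}^s(\varphi_\sigma-W_\sigma B)\,d\sigma$. Decompose $[\inf I,s]$ according to the binary digits of $s$. Each $I'\in\D_d(I)$ occurs for a set of $s$ of measure at most $2^{-d}|I|$, so \eqref{stable} gives $\int_I\|\Phi\|\lesssim\kappa^{1/2}|I|\mu$. At the endpoints of intervals in $\D_{4L}(I)$ it gives $\|\Phi\|\lesssim\kappa^{1/2}T\mu$. Integrating by parts,
\[
\sum_{I'\in\D_{4L}(I)}\Big\|\int_{I'}\tau_{t(s)}\Phi'(s)\,ds\Big\|\lesssim T^4\kappa^{1/2}T\mu+\alpha\kappa^{1/2}|I|\mu\lesssim T^{-5}\mu .
\]
Let $t_{I'}$ be the value of $t$ at the centre of $I'\in\D_{4L}(I)$. On $I'$ we have $\|\tau_{t(s)}B-\tau_{t_{I'}}B\|\lesssim T^{-4}\|B\|$. Combining these estimates with \eqref{stable} for $\tilde\ell$,
\[
\sum_{I'\in\D_{4L}(I)}\|w(I')\tau_{t_{I'}}B-\tilde w(I')\tilde B\|\lesssim T^{-4}\mu .
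\]
Call $I'$ regular if $w(I')>0$ and its summand is at most $T^{-2}w(I')\|B\|$. The other intervals carry a fraction $O(T^{-2})$ of $w(I)$, hence also of $\tilde w(I)$.

If $I'$ and $I''$ are regular, eliminating $\tilde B$ gives $\|\tau_{t_{I'}-t_{I''}}B-\gamma B\|\lesssim T^{-2}\|B\|$ for some real $\gamma$. By \eqref{arch}, $|t_{I'}-t_{I''}|\lesssim T^{-2}$. So all regular intervals lie in an interval of length $O(T^{-2}|I|)$. For large $L$ this meets at most two members of $\D_L(I)$.
\end{proof}

\begin{lem}\label{far}
Suppose $R\le\alpha|I|\le R^2$. If $I$ is not rough for $\ell$, then it is weak for $\tilde\ell$.
\end{lem}

\begin{proof}
Put $g=\Psi(I)/|I|$ and $\Phi(s)=\int_{\inf I}^s(\varphi_\sigma-g)\,d\sigma$. Then $\Phi$ vanishes at both ends of $I$. Since $I$ is not rough, $\|\Phi\|\lesssim R^{-10}w(I)$ throughout $I$. Also $|t(s)|\lesssim R^2$, and $w(I)\lesssim R^2\tilde w(I)$ by \eqref{peetre}. Integration by parts gives
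\[
\Big\|\tilde\Psi(I)-\int_I\tau_{t(s)}g\,ds\Big\|\lesssim R^2\cdot R^4\cdot R^{-10}w(I)\lesssim R^{-2}\tilde w(I).
\]
The remaining integral equals $\pm\alpha^{-1}(\tau_{t_2}-\tau_{t_1})\partial_y^{-1}g$, where $t_1,t_2$ are the values of $t$ at the ends of $I$. By \eqref{peetre},
\[
|\tau_{t_i}\partial_y^{-1}g(y)|\lesssim(\alpha|I|)^a(1+|y|)^a\,\tilde w(I)/|I| .
\]
Therefore $\|\tilde B(I)\|\lesssim R^{a-1}\le c^3$. This is less than $c^2$ when $c$ is small.
\end{proof}

\section{Estimate on each segment}

Let $E$ be the set of $z$ for which some admissible interval $I_z\ni x$, chosen measurably, satisfies
\begin{equation}\label{defE}
|A_{I_z}\varphi(z)|>1,\qquad A_{I_z}W(z)\le2/c .
\end{equation}
Put the measure $d\nu(z)=dz/|I_z|$ on $E$. In this section we fix $z\in E$ and use the notation of Section \ref{secgeo} with $\ell=\ell_z$. All intervals are dyadic subintervals of $I_z$.

The directions of the field along $\ell$ are recorded by
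\[
\theta_z(x')=u(x',\ell(x'))-u(z),\qquad\beta_I(S)=\frac{|\{x'\in I:\theta_z(x')\in S\}|}{|I|}.
\]
For an integer $m\ge0$, call $I$ \emph{$(m,t)$-sparse} if $\beta_{I'}([-t,t])\le2^{-m}$ whenever $I\subset I'\subset I_z$. Since the sets $\{|\theta_z|\le t\}$ are nested, for every $I$ the set
\begin{equation}\label{rank}
X_{I,m}=\big\{x'\in I:\beta_I\big([-|\theta_z(x')|,|\theta_z(x')|]\big)\le2^{-m}\big\}\quad\text{has}\quad|X_{I,m}|\le2^{-m}|I|.
\end{equation}
Let $\mu_m(s)$ be the $\nu$-measure of the set of $z'=(x',y')\in E$ such that
\[
s\in I_{z'}\subset I_z,\qquad|y'-\ell(x')|\le10R^2,\qquad I_{z'}\text{ is }(m,|\theta_z(x')|)\text{-sparse}.
\]

Cut each interval $\pm(2^j,2^{j+1}]$ into $T$ equal pieces, called \emph{cells}. A \emph{window} at $s$ is a finite nonempty set of dyadic intervals of consecutive scales, all containing $s$. A window $U$ is an \emph{$m$-switch} if, for some $t$, its smallest interval is $(m,t)$-sparse and there are at most $T^2$ cells $\omega\subset[-t,t]$ with
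\[
\sum_\omega\max_{I\in U}\beta_I(\omega)\ge20L\,2^{-m}.
\]

\begin{lem}\label{good}
There is a set $G_z\subset I_z$ with $\int_{G_z}W_s\,ds\ge c^2|I_z|$ such that the following hold for each $s\in G_z$, with $Z=h+\log(2+W_s)$.
\begin{enumerate}
\item[(i)] $W_s\ge c^{10}$, and at most $n_0$ intervals containing $s$ are unstable or weak.
\item[(ii)] The scales of the concentrated intervals containing $s$ are covered by $O(Z/L)$ runs of $L$ consecutive integers.
\item[(iii)] At most $R^{46}Z$ intervals containing $s$ are rough.
\item[(iv)] $\mu_m(s)\lesssim R^22^{-m}(Z+m)$ for every $m\ge0$.
\item[(v)] Let $U_1,\dots,U_n$ be disjoint windows at $s$, listed from large intervals to small ones. If $U_i$ is an $m_i$-switch and $m_1\ge\dots\ge m_n$, then $n\lesssim m_1+Z$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Unstable and weak intervals.} By \eqref{defE}, $w(I_z)\le2|I_z|/c$ and $\En(I_z)\gtrsim c|I_z|$. Let $k(I)$ count the unstable or weak intervals strictly containing $I$, and let $k(s)$ count those containing $s$.

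Starting from $\{I_z\}$, refine the partition repeatedly as follows. A weak interval is left alone. An unstable interval that is not weak is replaced by $\D_d(I)$, with $d$ as in the definition. Any other interval is replaced by its two halves. The sum $\sum_I\En(I)e^{-\kappa k(I)}$ never decreases, by \eqref{pyth} and because $k$ increases by at most $d$ in a replacement by $\D_d(I)$. The weak intervals contribute at most $c^4w(I_z)\le2c^3|I_z|$. In the limit,
\[
c|I_z|\lesssim\int_{I_z}W_se^{-\kappa k(s)}\,ds .
\]
The set $\{k>n_0\}$ contributes at most $2c^3|I_z|$. Hence $\int_{\{k\le n_0\}}W_s\,ds\ge2c^2|I_z|$ for small $c$.

We obtain $G_z$ from $\{k\le n_0\}$ by five applications of the following observation. If $X\ge0$ and $\int_{I_z}X\lesssim c^{-1}|I_z|$, then
\begin{equation}\label{cheb}
X(s)\le c^{-10}W_s\quad\text{outside a set on which}\quad\int W_s\,ds\lesssim c^9|I_z| .
\end{equation}
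The choice $X=1$ completes (i).

{\bf Concentrated intervals.} Put $F(I)=(|I|w(I))^{1/2}$. The sum of $F$ over the two halves of $I$ is at most $F(I)$. If $I$ is concentrated, the Cauchy--Schwarz inequality gives
\[
\sum_{I'\in\D_L(I)}F(I')\le3T^{-1/2}F(I).
\]
Refine $\{I_z\}$ by replacing each concentrated interval by $\D_L(I)$ and each other interval by its halves. Let $k_1(s)$ count the replacements of the first kind among intervals containing $s$. Every concentrated interval containing $s$ is either replaced or skipped in one of these, so $k_1(s)$ runs suffice in (ii). By Lebesgue's theorem and Fatou's lemma,
\[
\int_{I_z}W_s^{1/2}(T^{1/2}/3)^{k_1(s)}\,ds\le F(I_z)\lesssim c^{-1}|I_z|.
\]
Now \eqref{cheb} gives $k_1(s)\lesssim Z/L$.

{\bf Rough intervals.} On the cone $\|g\|\le\sqrt2\,b$ consider
\[
\Theta(b,g)=b^{1/2}-\|g\|^2b^{-3/2}/200,
\]
which is comparable to $b^{1/2}$. Direct differentiation shows that its second derivative in a direction $(\dot b,\dot g)$ is at most $-b^{-3/2}(\dot b^2+\|\dot g\|^2)/200$. Put $F(I)=|I|\Theta(w(I)/|I|,\Psi(I)/|I|)$. By concavity, subdividing does not increase the sum of $F$.

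Let $I$ be rough and $b=w(I)/|I|$. For one subinterval of relative length $R^{-10}$, the argument of $\Theta$ differs from that for $I$ by $\gtrsim R^{-10}b$. Between the two arguments the first coordinate is at most $R^{10}b$. By Taylor's formula, subdividing $I$ into $R^{10}$ parts reduces the sum of $F$ by a fraction $\gtrsim R^{-10}R^{-15}R^{-20}$. The preceding argument now bounds the number of such replacements by $O(R^{45}Z)$. Each covers $10\log_2R$ scales, which gives (iii).

{\bf The functions $\mu_m$.} Write $\mu_m=\sum_Ia_I\one_I$, where $a_I$ is the contribution of the points with $I_{z'}=I$. If $z'$ contributes and $I_{z'}\subset I$, then $x'\in X_{I,m}$. By \eqref{rank},
\[
\sum_{I'\subset I}a_{I'}|I'|\le20R^22^{-m}|I| .
\]
The John--Nirenberg inequality for Carleson sequences gives $\int_{I_z}\exp(\gamma2^m\mu_m/R^2)\lesssim|I_z|$ for an absolute $\gamma>0$. Apply \eqref{cheb} to $X=\sum_m2^{-m}\exp(\gamma2^m\mu_m/R^2)$ to get (iv).

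{\bf Switches.} Fix $m$ and an interval $I^*$. We claim that the points $s\in I^*$ having an $m$-switch made of subintervals of $I^*$ form a set of measure at most $|I^*|/8$.

For a cell $\omega$, let $X_\omega=X_{I^*,m}\cap\theta_z^{-1}(\omega)$, and let $M_\omega$ be the dyadic maximal function of $\one_{X_\omega}$ on $I^*$. For the cells and intervals of such a switch, sparseness gives $\beta_I(\omega)\le\min(M_\omega(s),2^{-m})$. The cells with $M_\omega(s)<2^{-m}T^{-2}$ contribute at most $2^{-m}$ in total. So
\[
Y(s):=\sum_\omega\min(M_\omega(s),2^{-m})\one_{\{M_\omega(s)\ge2^{-m}T^{-2}\}}\ge(20L-1)2^{-m},
\]
where the sum is now over all cells. The sets $X_\omega$ are disjoint. By the weak $(1,1)$ inequality and \eqref{rank}, $\int_{I^*}Y\le(1+2\log T)2^{-m}|I^*|$. This proves the claim.

Now fix $m_1\ge\dots\ge m_n$. Select the maximal intervals that are the smallest member of an $m_1$-switch. Inside each of them do the same with $m_2$, using only its subintervals, and continue. This shows that the set $S_{m_1,\dots,m_n}$ of points having windows as in (v) has measure at most $8^{-n}|I_z|$. For given $m_1$ and $n$ there are at most $2^{m_1+n}$ sequences. Hence
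\[
X=\sum_{n\ge1}\ \sum_{m_1\ge\dots\ge m_n\ge0}2^n4^{-m_1}\one_{S_{m_1,\dots,m_n}}
\]
has integral $O(|I_z|)$, and \eqref{cheb} gives (v).
\end{proof}

\section{Organizing all segments to finish the proof}\label{secall}

The sets $G_z$ are defined by countably many measurable conditions, so they are jointly measurable in $(z,s)$. Fix a point $P=(s,y_0)$ and put
\[
\mathcal S=\mathcal S_P=\{z\in E:\ s\in G_z,\ |\ell_z(s)-y_0|\le1\},\qquad Z=h+\log(2+W(P)).
\]
By \eqref{peetre}, this $Z$ is within $\log2$ of the one in Lemma \ref{good}, for every $z\in\mathcal S$. The measure $\nu(\mathcal S)$ is finite because only finitely many lengths occur.

\begin{prop}\label{count}
Let $\delta=(p-1)/2$. If $L$ is large enough, then $\nu(\mathcal S)\le\exp(\delta Z+C_ph^2)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{main}, assuming Proposition \ref{count}]
By Lemma \ref{good}, \eqref{peetre} and Fubini's theorem,
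\[
c^2|E|\le\int_E\int_{G_z}W(s,\ell_z(s))\,ds\,d\nu(z)\le\int_{\R^2}W(P)\,\nu(\mathcal S_P)\,dP .
\]
The set $\mathcal S_P$ is empty unless $W(P)\ge c^{10}/2$. Thus $|E|\le e^{C_ph^2}\int_{\{W\ge c^{10}/2\}}W^{1+\delta}$. Applying this to $\varphi/\lambda$ gives
\[
|\{\lambda<M_c\varphi\le2\lambda\}|\le e^{C_ph^2}\lambda^{-1-\delta}\int_{\{W\ge c^{10}\lambda/2\}}W^{1+\delta}.
\]
Multiply by $\lambda^p$ and sum over $\lambda\in2^{\Z}$. Since $1+\delta<p$, we get $\|M_c\varphi\|_p^p\le e^{C_ph^2}\|W\|_p^p$.
\end{proof}

The rest of this section proves Proposition \ref{count}. A scale is called unstable, concentrated or rough for $z$ if the interval of that scale containing $s$ lies in $I_z$ and has that property for $\ell_z$. It is \emph{essential} for $z$ if it is unstable or concentrated. By Lemma \ref{good}, the essential scales of $z$ are covered by $O(Z/L+n_0)$ runs of $L$ integers. Put $j(\alpha)=\lceil\log_2\alpha\rceil$.

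\subsection{Passing to a subfamily with few branching scales}

\begin{lem}\label{select}
Put $D=R^{47}Z$. There is $\mathcal S'\subset\mathcal S$ with $\nu(\mathcal S)\le4D^{n_0}\nu(\mathcal S')$ and the following property. If $z,\tilde z\in\mathcal S'$ and $\alpha=|u(z)-u(\tilde z)|$ satisfies $\alpha\min(|I_z|,|I_{\tilde z}|)\ge R^2$, then $j(\alpha)$ is essential for both.
\end{lem}

\begin{proof}
Let $\mathcal A(z)$ be the set of integers within $2\log_2R+1$ of a rough scale of $z$. By Lemma \ref{good}(iii) it has at most $D$ elements.

Consider any pair in $\mathcal S$ with $\alpha\min(|I_z|,|I_{\tilde z}|)\ge R^2$. More than $n_0$ intervals $I\ni s$ satisfy $R\le\alpha|I|\le R^2$, so one of them is not weak for $\tilde z$. By Lemma \ref{far} it is rough for $z$. Hence $j(\alpha)\in\mathcal A(z)$, and by symmetry $j(\alpha)\in\mathcal A(\tilde z)$. Moreover, $w(I)>0$ for every $I\ni s$, since otherwise infinitely many intervals containing $s$ would be weak. By Lemma \ref{near}, $j(\alpha)$ is either concentrated for both points or unstable for at least one.

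Mark each integer independently with probability $1/D$. Keep $z$ if all its unstable scales are marked and no other member of $\mathcal A(z)$ is marked. This has probability at least $D^{-n_0}/4$, so some outcome keeps a set $\mathcal S'$ of the required measure. If $z$ and $\tilde z$ are kept and $j(\alpha)$ is unstable for one, then it is marked, and so it is unstable for the other.
\end{proof}

\subsection{The tree of slopes}

For $|x-s|\le1$ let $\sigma(x)$ be the unique solution of $\sigma=u(x,y_0+(x-s)\sigma)$. It is the slope of the line of the field that is based above $x$ and passes through $P$. By \eqref{lip}, for $z\in\mathcal S$ and $x\in I_z$,
\begin{equation}\label{sigma}
|\theta_z(x)-(\sigma(x)-u(z))|\le\eta\,(1+|\sigma(x)-u(z)|).
\end{equation}
In particular $|\sigma(x)-u(z)|\le2\eta$ if $z=(x,y)$. Define
\[
b_I(u_0,\rho)=|\{x\in I:|\sigma(x)-u_0|\le10\rho\}|/|I| .
\]

A \emph{node} consists of a set $\mathcal Y\subset\mathcal S'$, a slope $u_0$, a radius $\rho\ge1$, a window $V$ at $s$ and an integer $m\ge0$, such that
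\[
I_z\in V\ \text{ and }\ |u(z)-u_0|\le\rho\quad(z\in\mathcal Y),\qquad b_I(u_0,\rho)\le2^{-m}\quad(I\in V).
\]
The root has $\mathcal Y=\mathcal S'$, $m=0$, and $\rho$ and $V$ large enough. In any node, \eqref{sigma} shows that
\begin{equation}\label{sparse}
\text{every $I\in V$ with $I\subset I_z$ is $(m,7\rho)$-sparse for $z\in\mathcal Y$.}
\end{equation}

Call $z,z'\in\mathcal Y$ \emph{transversal} if $|u(z)-u(z')|\min(|I_z|,|I_{z'}|)\ge4R^2$. Let $\alpha\le2\rho$ be the supremum of $|u(z)-u(z')|$ over transversal pairs, with $\alpha=0$ if there are none. Call $z$ \emph{long} if $\alpha|I_z|\ge8R^2$, and \emph{short} otherwise.

{\bf Short elements.} Choose $z_0\in\mathcal Y$ with $|I_{z_0}|$ maximal. Every short $z=(x,y)$ satisfies $|u(z)-u(z_0)|\le8R^2/|I_z|$, whether or not it is transversal to $z_0$. Hence $|y-\ell_{z_0}(x)|\le10R^2$. Also $|\theta_{z_0}(x)|\le7\rho$ by \eqref{sigma}. By \eqref{sparse}, $z$ is counted in the function $\mu_m(s)$ belonging to $z_0$. So Lemma \ref{good}(iv) gives
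\begin{equation}\label{short}
\nu(\{z\in\mathcal Y:z\text{ is short}\})\lesssim R^22^{-m}(Z+m).
\end{equation}

{\bf Long elements.} Suppose there are some. Choose a transversal pair $z_1,z_2$ whose slopes differ by more than $\alpha/2$. Both have $|I_{z_i}|\ge4R^2/\alpha$. Every long $z$ satisfies $|u(z)-u(z_1)|\le\alpha$, whether or not it is transversal to $z_1$. For $i=1$ or $i=2$ we then have $\alpha/4\le|u(z)-u(z_i)|\le2\alpha$. By Lemma \ref{select},
\begin{equation}\label{ess}
\text{every long $z$ has an essential scale within $2$ of $j(\alpha)$.}
\end{equation}

Put $\rho'=\alpha/T$, so $\rho'\ge1$. Take a maximal $\rho'$-separated set $\{u_k\}$ among the slopes of the long elements. It has at most $2T+1$ members. Assign each long $z$ to some $u_k$ within $\rho'$ of $u(z)$. For $I\in V$ we have
\[
b_I(u_k,\rho')\le2^{-m},\qquad\sum_kb_I(u_k,\rho')\le21\cdot2^{-m}.
\]
For a window $U\subset V$ put $S(U)=\sum_k\max_{I\in U}b_I(u_k,\rho')$. Starting from its smallest interval, cut $V$ into windows $U_0,U_1,\dots$, closing each as soon as $S(U_i)\ge(41+520L)2^{-m}$. The last window may fail to reach this value. In all cases $S(U_i)\lesssim L2^{-m}$.

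\begin{lem}\label{sw}
If $z$ is long and $I_z\in U_i$, then $U_0,\dots,U_{i-1}$ are $m$-switches for $z$.
\end{lem}

\begin{proof}
At most $41$ of the $u_k$ lie within $20\rho'$ of $u(z)$, and each contributes at most $2^{-m}$ to $S(U)$. For any other $k$ we have $20\rho'<|u_k-u(z)|\le2\alpha$. If $|\sigma(x)-u_k|\le10\rho'$, then \eqref{sigma} and $\eta=1/(4T)$ give
\[
|\theta_z(x)-(u_k-u(z))|\le11\rho',\qquad9\rho'\le|\theta_z(x)|\le3\alpha .
\]
At most $T^2$ cells meet the range $9\rho'\le|\theta|\le3\alpha$. They have length at most $3\rho'$ and lie in $[-7\rho,7\rho]$. Each is relevant to at most $26$ values of $k$. Therefore, for $U=U_0,\dots,U_{i-1}$,
\[
S(U)\le41\cdot2^{-m}+26\sum_\omega\max_{I\in U}\beta_I(\omega),
\]
where the sum is over these cells. Together with \eqref{sparse}, this proves the lemma.
\end{proof}

The \emph{children} of the node are indexed by pairs $(i,k)$. The child $(i,k)$ consists of the long $z$ that have $I_z\in U_i$ and are assigned to $u_k$. Its slope is $u_k$, its radius is $\rho'$ and its window is $U_i$. Its integer $m_{i,k}$ is the largest $m'\le m+L$ such that $b_I(u_k,\rho')\le2^{-m'}$ for all $I\in U_i$. Empty children are discarded. Then $m\le m_{i,k}\le m+L$, and for each fixed $i$,
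\begin{equation}\label{kraft}
\sum_k2^{-m_{i,k}}\le2S(U_i)+(2T+1)2^{-m-L}\lesssim L2^{-m}.
\end{equation}

\subsection{Summing over the tree}

In passing to a child, $\alpha$ decreases by a factor of at least $T/2$. By \eqref{ess} and the bound on essential scales, the tree has depth at most
\[
K=\lceil C(Z/L+n_0)\rceil .
\]
So every element of $\mathcal S'$ is short in some node, and $m\le LK$ in every node.

Consider a node at depth $d$, reached through the indices $(i_1,k_1),\dots,(i_d,k_d)$. By Lemma \ref{sw}, each of its elements has $i_1+\dots+i_d$ switches. The switches produced after step $l$ lie inside the window chosen at step $l$. They therefore consist of larger intervals than those produced at step $l$, and their values of $m$ are at least as large. Lemma \ref{good}(v) applies and gives
\[
i_1+\dots+i_d\le n:=\lceil C(LK+Z)\rceil .
\]
There are $\binom{n+d}d\le(L+1)^de^{n/L}$ such sequences. For each of them, \eqref{kraft} shows that the sum of $2^{-m}$ over $k_1,\dots,k_d$ is at most $(CL)^d$. By \eqref{short},
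\[
\nu(\mathcal S')\lesssim R^2(Z+LK)(CL^2)^Ke^{n/L}.
\]
The constants $C$ here are absolute. Since $n_0+\log R\le C_ph$, Lemma \ref{select} yields
\[
\log\nu(\mathcal S)\le C\,\frac{\log L}L\,Z+C_ph(h+\log Z).
\]
Choose $L$ so that $C\log L/L\le\delta/2$, and use $C_ph\log Z\le\delta Z/2+C_p'h^2$. This proves Proposition \ref{count}, and with it Theorem \ref{thmM}.

\section{The Hilbert transform}

We now prove Theorem \ref{thmH}. Make the reductions of Section \ref{secred}. Changing a truncation by a bounded factor costs one average at a single scale. It therefore suffices to bound $H=\sum_rH_r$, summed over dyadic $r\in[2^{-J},2^{-10}]$, where
\[
H_rf(z)=\int f(x+t,\ell_z(x+t))\chi_r(t)\,dt,\qquad\chi_r(t)=\psi(t/r)/t,
\]
and $\psi$ is smooth, even and supported in $1/2\le|t|\le2$. As in Lemma \ref{lemLP}, \eqref{dgtz} and Littlewood--Paley theory give
\begin{equation}\label{HLP}
\|Hf\|_p\lesssim\|f\|_p+\Big\|\Big(\sum_k|HP_kf|^2\Big)^{1/2}\Big\|_p .
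\end{equation}
Let $\mathcal M$ be the centred maximal operator along $\ell_z$ with radii in $[2^{-J},2^{-5}]$. We have shown that its norm on $L^p$ is $\lesssim\Gamma_p(J)$. By positivity the same bound holds on $L^p(\ell^\infty)$, hence by interpolation on $L^p(\ell^2)$.

Fix $k$, and dilate in $y$ so that $k=0$. Let $\varphi=P_0f$, with Peetre maximal function $W$. Let $\Lambda$ be a large power of $2$ and $K=C_1\log\Lambda$, with $C_1$ a large constant. Put
\[
E_r=\Big\{z:\Big|\sum_{r'\le r}H_{r'}\varphi(z)\Big|>K\,\mathcal MW(z)\Big\}.
\]
Considering the largest $r$ with $z\notin E_r$, if there is one, we see that
\begin{equation}\label{split}
|H\varphi|\le K\,\mathcal MW+\sum_r\one_{E_r}|H_r\varphi| .
\end{equation}

\begin{lem}\label{thin}
Let $\ell$ be a line of slope $u_0$ and $I$ an interval of length $8r$. The set of $x\in I$ for which $z=(x,\ell(x))$ lies in $E_r$ and $|u(z)-u_0|\le\Lambda/r$ has measure $O(\Lambda^{-2}r)$.
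\end{lem}

\begin{proof}
Put $g(s)=\varphi(s,\ell(s))$ and $r_1=r/\Lambda$, and let $x$ be in the set. The scales $r'\in(r_1,r]$ contribute $O(\log\Lambda)\,\mathcal MW(z)$ to the sum defining $E_r$. In particular $r_1\ge2^{-J}$ if $C_1$ is large. For $r'\le r_1$, \eqref{peetre} shows that replacing $\ell_z$ by $\ell$ changes $H_{r'}\varphi(z)$ by $O(r'/r_1)\,\mathcal MW(z)$. Hence
\[
|Sg(x)|\ge\tfrac K2\,\mathcal MW(z),\qquad Sg(x):=\sum_{2^{-J}\le r'\le r_1}\int g(x+t)\chi_{r'}(t)\,dt .
\]
Cut $I$ into intervals $I'$ of length $r_1$. Let $\tilde g$ be the conditional expectation of $g\one_{5I'}$ on dyadic intervals of length $2^{-J}$, and let $M_0$ be the Hardy--Littlewood operator. If $x\in I'$, then \eqref{peetre} and the smoothness of $\chi_{r'}$ give
\[
M_0\tilde g(x)+|Sg(x)-S\tilde g(x)|\lesssim\mathcal MW(z).
\]
So $|S\tilde g(x)|>\gamma KM_0\tilde g(x)$ for a fixed $\gamma>0$.

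Karagulyan's inequality (\cite{Kar}; see also \cite{OPR}) states that, for a Calder\'on--Zygmund operator $S$ and a function $\tilde g$ supported in an interval $I_0$,
\[
|\{x\in I_0:|S\tilde g(x)|>\lambda M_0\tilde g(x)\}|\lesssim e^{-\gamma'\lambda}|I_0| .
\]
Here $\gamma'>0$ depends only on the Calder\'on--Zygmund constants, which are uniform for our operators $S$. Apply this with $I_0=7I'$, sum over $I'$, and take $C_1$ large.
\end{proof}

\begin{lem}\label{schur}
The operator $\one_{E_r}H_r\tilde P_0$ has $L^2$ norm $O(\Lambda^{-1/2})$.
\end{lem}

\begin{proof}
The kernel of $H_r\tilde P_0(H_r\tilde P_0)^*$ is
\[
\mathcal K(z,z')=\int\chi_r(s-x)\chi_r(s-x')\,q(\ell_z(s)-\ell_{z'}(s))\,ds,
\]
where $q$ is a Schwartz function with frequencies away from zero. With $\alpha=|u(z)-u(z')|$, integration by parts gives
\[
|\mathcal K(z,z')|\lesssim r^{-1}\one_{|x-x'|\le4r}(1+\alpha r)^{-3}(1+|y'-\ell_z(x')|)^{-2}.
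\]
Integrate over $z'\in E_r$. The region where $\alpha r>\Lambda$ or $|y'-\ell_z(x')|>\Lambda$ contributes $O(\Lambda^{-1})$. The remaining region contributes $O(\Lambda\cdot\Lambda^{-2})$, by Lemma \ref{thin} applied to the lines $\ell_z+t$ with $|t|\le\Lambda$. Schur's test concludes the proof.
\end{proof}

Restore the index $k$, and write $W_k$ and $E_{r,k}$ for the corresponding objects. By the Fefferman--Stein inequality and $ap>1$, we have $\|(\sum_kW_k^2)^{1/2}\|_p\lesssim\|f\|_p$. So the first term of \eqref{split} contributes $O(K\Gamma_p(J)\|f\|_p)$ to \eqref{HLP}.

For fixed $r$, consider the linear map $(f_k)\mapsto(\one_{E_{r,k}}H_r\tilde P_kf_k)$. By Lemma \ref{schur} it has norm $O(\Lambda^{-1/2})$ on $L^2(\ell^2)$. It involves a single scale, so it has norm $O(1)$ on $L^{p_1}(\ell^2)$ for a fixed $p_1\in(1,p)$. Its norm on $L^p(\ell^2)$ is therefore $O(\Lambda^{-\gamma})$ for some $\gamma=\gamma(p)>0$. Take $f_k=P_kf$ and $\Lambda$ comparable to $J^{1/\gamma}$. The sum over $r$ in \eqref{split} then contributes $O(\|f\|_p)$, while $K\lesssim\log J$. After enlarging $C_p$, this proves Theorem \ref{thmH}.

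\begin{thebibliography}{99}
\bibitem{Ba} M. Bateman, $L^p$ estimates for maximal averages along one-variable vector fields in $\R^2$, Proc. Amer. Math. Soc. 137 (2009), 955--963.
\bibitem{BT} M. Bateman and C. Thiele, $L^p$ estimates for the Hilbert transforms along a one-variable vector field, Anal. PDE 6 (2013), 1577--1600.
\bibitem{Bo} J. Bourgain, A remark on the maximal function associated to an analytic vector field, in Analysis at Urbana I, London Math. Soc. Lecture Note Ser. 137, 1989.
\bibitem{CWW} S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, Some weighted norm inequalities concerning the Schr\"odinger operators, Comment. Math. Helv. 60 (1985).
\bibitem{De} C. Demeter, Singular integrals along $N$ directions in $\R^2$, arXiv:1001.1998.
\bibitem{DGTZ} F. Di Plinio, S. Guo, C. Thiele and P. Zorin-Kranich, Square functions for bi-Lipschitz maps and directional operators, J. Funct. Anal. 275 (2018), arXiv:1706.07111.
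\bibitem{Guo} S. Guo, A geometric proof of Bourgain's $L^2$ estimate of maximal operators along analytic vector fields, arXiv:1506.08633.
\bibitem{Guo2} S. Guo, Hilbert transform along measurable vector fields constant on Lipschitz curves: $L^p$ boundedness, arXiv:1409.3010.
\bibitem{GT} S. Guo and C. Thiele, Hilbert transforms along Lipschitz direction fields: a lacunary model, arXiv:1603.03317.
\bibitem{Kar} G. A. Karagulyan, Exponential estimates of the Calder\'on--Zygmund operator and related questions about Fourier series, Math. Notes 71 (2002).
\bibitem{Ka} N. H. Katz, A partial result on Lipschitz differentiation, Contemp. Math. 320 (2003).
\bibitem{LL1} M. Lacey and X. Li, Maximal theorems for the directional Hilbert transform on the plane, Trans. Amer. Math. Soc. 358 (2006).
\bibitem{LL2} M. Lacey and X. Li, On a conjecture of E. M. Stein on the Hilbert transform on vector fields, Mem. Amer. Math. Soc. 205 (2010).
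\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, Differentiation in lacunary directions, Proc. Nat. Acad. Sci. USA 75 (1978).
\bibitem{OA} OpenAI, A uniform Hilbert transform estimate for Lipschitz directions, preprint, September 2026, github.com/openai/math.
\bibitem{OPR} C. Ortiz-Caraballo, C. P\'erez and E. Rela, Exponential decay estimates for singular integral operators, Math. Ann. 357 (2013), arXiv:1204.1666.
\bibitem{SS} E. M. Stein and B. Street, Multi-parameter singular Radon transforms III: real analytic surfaces, Adv. Math. 229 (2012).
\bibitem{Zh} L. Zhang, A unified geometric perspective on Zygmund's maximal function conjecture and related questions for the Stein Hilbert transform, arXiv:2605.04394.
\end{thebibliography}

\end{document}
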